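\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\mcs}{{\mathcal S}}
\newcommand{\mcb}{{\mathcal B}}
\newcommand{\mca}{{\mathcal A}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Om}{\Omega}
\newcommand{\Ob}{\overline\Omega}

\begin{document}
\title{Steady downstream water waves never overhang}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional steady gravity waves that travel downstream on a sheared current over a flat bed. The free surface may be any simple curve. We assume neither symmetry nor monotonicity, nor the absence of interior stagnation points, nor any connection with a bifurcation curve. For constant vorticity we prove that every such wave is a graph of slope less than $1$ and has no critical layer. For an arbitrary vorticity function of the favorable sign, with the stream function lying between its boundary values, the same holds with slope at most $2\sqrt2$. In both cases the height of a periodic wave is less than $3/8$ of its period. We deduce that waves of extreme form exist for every period, every mass flux and every favorable vorticity function.
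\end{abstract}

\maketitle

\section{Introduction}

The shape of a steep water wave depends strongly on the current beneath it. A current sheared in the direction of propagation is called {\it favorable}, and the waves on it {\it downstream} waves. The opposite shear is {\it adverse} and carries {\it upstream} waves. Computations \cite{KS,DP} have long indicated that upstream waves can develop critical layers and overhanging profiles, whereas downstream waves keep moderate slopes. The first half of this picture is now rigorous: overhanging waves with adverse constant vorticity have been constructed in \cite{CH,DDMW,Go,HW}. This paper is about the second half.

For irrotational flows there are two classical results. No steady wave overhangs, as shown by Spielvogel \cite{Sp}, Toland \cite{To} and V\u{a}rv\u{a}ruc\u{a} \cite{V0}. Moreover, Amick \cite{Am} proved that the inclination of Stokes waves stays below $31.15^\circ$.

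With vorticity, the known results concern particular families of waves. Constantin, Strauss and V\u{a}rv\u{a}ruc\u{a} \cite{CSV2} treated the downstream waves of constant vorticity on the global bifurcation curve of \cite{CSV1}. They showed by continuation along the curve that these waves do not overhang, and they bounded their amplitude. Global bifurcation for general vorticity, with overhanging allowed, is developed in \cite{WW}. Strauss and Wheeler \cite{SW} obtained a bound of $45^\circ$ on connected sets of symmetric, monotone, unidirectional waves that contain a parallel flow. They need sign conditions on the vorticity function and on two of its derivatives, as well as an inequality at the trough whose validity for large vorticity they leave open. For an arbitrary favorable vorticity function, Kozlov and Lokharu \cite{KL} bounded the slope of symmetric, monotone, unidirectional waves by a quantity that becomes infinite as stagnation is approached. The amplitude bound of Lokharu, Wahl\'en and Weber \cite{LWW} for constant vorticity needs no symmetry, but it presupposes a graph and a unidirectional flow.

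Not all steady waves are symmetric and monotone \cite{BDT,Ko,WYZ}, and a continuation argument cannot see solutions that are disconnected from the parallel flows. Our aim is to obtain bounds that hold for each downstream wave individually. We write $\psi$ for the stream function, normalized to vanish on the surface $\mcs$, $\omega(\psi)$ for the vorticity and $Q/2g$ for the total head. Precise definitions are given in Section 2.

\begin{theorem}\label{main}
Consider any downstream wave of period $L$. Suppose that
\begin{equation}\label{hyp}
\text{either the vorticity is constant, or $\psi\ge0$ in the fluid.}
\end{equation}
Then the following statements hold.

(i) The wave does not overhang. The flow has no stagnation point and no critical layer, and the pressure below the surface exceeds the atmospheric pressure.

(ii) The slope of the surface, and that of every streamline, is at most $2\sqrt2$ in absolute value. If the vorticity is constant, it is less than $1$.

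(iii) Unless the surface is flat,
\[\max_{\mcs}Y-\min_{\mcs}Y<\frac{Q}{2g}-\min_{\mcs}Y<\frac{3L}{8}.\]

Statements (i) and (ii) also hold for solitary waves.
\end{theorem}

The condition $\psi\ge0$ says that the stream function lies between its boundary values. It is built into the usual formulation of the problem \cite{CS,V1}, in which $\omega$ is prescribed only on that interval. The constants in the theorem do not depend on the depth, on the flux, or on the size or distribution of the vorticity. For comparison, the bound of \cite{CSV2} that is uniform in the depth and the vorticity is $\pi L/(\pi-2)\approx 2.75\,L$.

Because these bounds do not deteriorate near stagnation, they lead to waves of extreme form.

\begin{theorem}\label{ext}
Let $L,M>0$ and $\alpha\in(0,1)$, and let $\omega\in C^{1,\alpha}[0,M]$ be nonnegative. There is a wave of period $L$, mass flux $M$ and vorticity function $\omega$, over a flat bed at finite positive depth, whose profile $Y=\eta(X)$ is even, is Lipschitz with $|\eta'|\le2\sqrt2$, and satisfies
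\[\eta(0)=\frac{Q}{2g}>\eta(X)\quad\text{for }0<|X|\le \frac L2 .\]
Its stream function is continuously differentiable up to the boundary, and its crests are stagnation points.
\end{theorem}

In \cite{V1} a limiting wave is obtained under additional conditions on $\omega$, and it is not excluded that it is flat. In \cite{KL} the period cannot be prescribed, and in general the limit may be a smooth solitary wave.

Section 2 contains the equations and some identities. In Section 3 we prove (i). As in \cite{Sp,CSV2}, we apply the maximum principle to the pressure. The obstacle is that the pressure is known to be a supersolution only where the flow is not reversed, which is what has to be proved. We add to the pressure a multiple of $\psi$ that is fixed by the strongest reversal in the flow. The resulting inequality then fails exactly at the point where this reversal occurs. A small multiple of $\psi$ of the opposite sign was used for unidirectional flows in \cite{KL}.

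In Section 4 we prove (ii). We use the flow force function, which was applied to steady waves in \cite{Ba,KL,KLW,Lo}. The new ingredient is a comparison principle with barriers that depend only on the height and on $\psi$, and so require no knowledge of the shape of the wave. Section 5 proves (iii), and Section 6 proves Theorem \ref{ext}. Section 7 discusses the physical meaning of the results. Solitary waves are treated in the Appendix (Section 8).

We do not know whether \eqref{hyp} can be dropped for non-constant vorticity. We also do not expect the constant $2\sqrt2$ to be optimal.

\section{Preliminaries}

Let $\mcs$ be a curve of class $C^3$ in the half-plane $\{Y>0\}$, without self-intersections and $L$-periodic in $X$. Let $\Om$ be the domain between $\mcs$ and the bed $\mcb=\{Y=0\}$. A {\it wave} is an $L$-periodic solution $\psi\in C^3(\Ob)$ of
\begin{subequations}\label{g}
\begin{align}
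\Delta\psi&=\omega(\psi)&&\text{in }\Om,\label{g1}\\
\psi&=0&&\text{on }\mcs,\\
\psi&=M&&\text{on }\mcb,\\
|\nabla\psi|^2+2gY&=Q&&\text{on }\mcs,\label{g4}
\end{align}
\end{subequations}
where $g>0$ and $\omega$ is of class $C^1$. Except for the limit in Theorem \ref{ext}, we assume that $Q>2gY$ on $\mcs$. In the frame moving with the wave the fluid velocity is $(\psi_Y,-\psi_X)$. The wave is {\it downstream} if
\begin{equation}\label{down}
\omega\ge0,\qquad \frac{\partial\psi}{\partial n}<0\quad\text{on }\mcs,
\end{equation}
where $n$ is the outer normal. Since $\nabla\psi\neq0$ on $\mcs$, the second condition only selects one of the two directions of flow along $\mcs$. For constant vorticity $\omega\equiv\Upsilon$ these are the signs of \cite{CSV2}, where the flux is $m=-M$.

Under \eqref{down} the function $\psi$ is subharmonic and takes positive values. The maximum principle and Hopf's lemma therefore give
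\begin{equation}\label{bed}
M>0,\qquad \psi<M\ \text{ in }\Om,\qquad \psi_Y<0\ \text{ on }\mcb .
\end{equation}

We shall use the depth below the stagnation level and the reversed velocity,
\[y=\frac{Q}{2g}-Y>0,\qquad (u,v)=(-\psi_Y,\psi_X)=(\psi_y,\psi_X),\qquad q=|\nabla\psi| .\]
We also put
\begin{equation}\label{defP}
\Gamma(t)=\int_0^t\omega,\qquad \lambda=\tfrac12q^2-\Gamma(\psi),\qquad P=gy-\lambda .
\end{equation}
Then $P$ is the excess of the pressure over its atmospheric value, and $P=0$ on $\mcs$. Equation \eqref{g1} gives the Euler equations
\begin{equation}\label{euler}
uu_X+vu_Y=\lambda_X,\qquad uv_X+vv_Y=\lambda_Y .
\end{equation}

Where $q>0$ we write $(u,v)=q(\cos\theta,\sin\theta)$. The subscripts $s$ and $n$ denote derivatives in the directions $(\cos\theta,\sin\theta)$ and $(-\sin\theta,\cos\theta)$. On $\mcs$ these are the tangent and, by \eqref{down}, the outer normal. In this frame \eqref{euler} reads $qq_s=\lambda_s$ and $q^2\theta_s=\lambda_n$, while incompressibility reads $q_s+q\theta_n=0$. Hence
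\begin{equation}\label{CR}
\lambda_s=-q^2\theta_n,\qquad \lambda_n=q^2\theta_s .
\end{equation}
Thus $\nabla\lambda$ is $q^2\nabla\theta$ rotated by a right angle, and
\begin{equation}\label{div}
\operatorname{div}(q^2\nabla\theta)=0,\qquad \operatorname{div}(q^{-2}\nabla\lambda)=0 .
\end{equation}
The first of these equations is central to the work of Hamel and Nadirashvili \cite{HN}. The second can be written as $q^2\Delta\lambda=2|\nabla\lambda|^2+2\omega\nabla\psi\cdot\nabla\lambda$. It follows that, for any constant $K$, the function $\Xi=P+K\psi$ satisfies
\begin{equation}\label{Xi}
q^2\Delta\Xi-2\omega\,\nabla\psi\cdot\nabla\Xi=-2|\nabla\lambda|^2-\omega\,(2gu+Kq^2).
\end{equation}

On the bed $v=0$, so that $\lambda_Y=0$ and $P_Y=-g$. On the surface we have
\begin{equation}\label{surf}
\begin{gathered}
q^2=2\lambda=2gy,\qquad q^2\theta_n=-\lambda_s=g\sin\theta,\\
a:=-P_n=g\cos\theta+q^2\theta_s .
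\end{gathered}
\end{equation}

Integrals over $\mcs$, $\mcb$ and $\Om$ are always taken over one period. Consider the Jordan curve formed by one period of $\mcs$ starting at a lowest point, two vertical segments, and a piece of the bed. The theorem of turning tangents, applied to this curve, shows that
\begin{equation}\label{turn}
\int_\mcs\theta_s\,ds=0 .
\end{equation}

Finally, an inequality $\Delta w\le C|\nabla w|$ can be written as $\Delta w+b\cdot\nabla w\le0$ with $b$ bounded. The strong minimum principle and Hopf's lemma therefore apply to it.

\section{Downstream waves do not overhang}

The following theorem is part (i) of Theorem \ref{main}.

\begin{theorem}\label{graph}
Every downstream wave that satisfies \eqref{hyp} has
\[u>0\ \text{ in }\Ob,\qquad P>0\ \text{ in }\Om\cup\mcb,\qquad a>0\ \text{ on }\mcs .\]
In particular, $\mcs$ is the graph of a function $Y=\eta(X)$.
\end{theorem}

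We need two lemmas. The first excludes stagnation points.

\begin{lemma}\label{nostag}
If a downstream wave has $\psi\ge0$, then $q^2\ge2\lambda\ge 2g\min_\mcs y>0$ in $\Ob$.
\end{lemma}

\begin{proof}
The first inequality holds because $\Gamma(\psi)\ge0$. Let $\lambda_0=g\min_\mcs y$. Choose a smooth function $\chi$ that equals $0$ on $(-\infty,\lambda_0/2]$, equals $1$ on $[\lambda_0,\infty)$, and has positive derivative in between. The field $\chi(\lambda)q^{-2}\nabla\lambda$, taken to be zero near the stagnation points, is of class $C^1$ in $\Ob$. Its normal component is $0$ on $\mcb$ and $\theta_s$ on $\mcs$. By \eqref{div} and \eqref{turn},
\[\iint_\Om\chi'(\lambda)\,\frac{|\nabla\lambda|^2}{q^2}\,dX\,dY=\int_\mcs\theta_s\,ds=0 .\]
Hence $\chi(\lambda)$ is constant. It equals $1$ on $\mcs$, so $\lambda\ge\lambda_0$ everywhere.
\end{proof}

The second lemma reduces the first alternative in \eqref{hyp} to the second. We prove it at the end of the section.

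\begin{lemma}\label{const}
Every downstream wave of constant vorticity has $\psi\ge0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{graph}]
By the two lemmas, the function
\[H=-\frac{2g\cos\theta}{\sqrt{2\lambda}}\]
is of class $C^2$ in $\Ob$. Let $K$ be its maximum. We have to show that $K<0$. Suppose instead that $K\ge0$.

We first derive a lower bound for $a$. Where $u<0$, Lemma \ref{nostag} gives $-2gu/q^2\le H\le K$. Thus $2gu+Kq^2\ge0$ everywhere, and the right side of \eqref{Xi} is nonpositive. On the bed $\Xi_Y=-g-Ku<0$, so the minimum of $\Xi$ is not attained there. Since $\Xi=0$ on $\mcs$, we obtain $\Xi>0$ in $\Om\cup\mcb$. Hopf's lemma then gives
\begin{equation}\label{lower}
a+Kq=-\Xi_n>0\quad\text{on }\mcs .
\end{equation}

Next we locate the maximum of $H$. As a function of $(\theta,\lambda)$, $H$ has no critical point, and the vectors $\nabla\theta$ and $\nabla\lambda$ are orthogonal by \eqref{CR}. Therefore $|\nabla\theta|+|\nabla\lambda|\le C|\nabla H|$. Together with \eqref{div}, this yields $|\Delta H|\le C|\nabla H|$. Now $H<0$ on $\mcb$ by \eqref{bed}. So the value $K$ is attained at a point $z_*\in\mcs$, and $H_n(z_*)>0$.

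By \eqref{CR} and \eqref{surf}, along $\mcs$ we have
\[H_s=\frac{2g}{q^3}\,\sin\theta\,(q^2\theta_s-g\cos\theta),\qquad
H_n=\frac{2g}{q^3}\,(g\sin^2\theta+q^2\theta_s\cos\theta).\]
We claim that
\begin{equation}\label{curv}
q^2\theta_s\le g\cos\theta\quad\text{at }z_* .
\end{equation}
If $\sin\theta\ne0$ at $z_*$, this holds with equality because $H_s=0$. Otherwise $\cos\theta=-1$, since $K\ge0$, and then $H_n>0$ means that $\theta_s<0$. The second derivative of $H$ along $\mcs$ at $z_*$ equals $-2gq^{-3}\theta_s(q^2\theta_s+g)$ and is nonpositive. This again gives \eqref{curv}.

From \eqref{surf} and \eqref{curv} we obtain $a\le2g\cos\theta=-Kq$ at $z_*$, which contradicts \eqref{lower}. Thus $\cos\theta>0$ in $\Ob$. In particular $u>0$, and $X$ is strictly increasing along $\mcs$. The argument leading to \eqref{lower} now applies with $0$ in place of $K$, and it gives the assertions about $P$ and $a$.
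\end{proof}

\begin{proof}[Proof of Lemma \ref{const}]
Let $\omega\equiv\Upsilon\ge0$. It suffices to prove that $u>0$, for then $\psi$ increases as one descends vertically from $\mcs$. Suppose that $\min u\le0$. The function $u$ is harmonic, and it is positive on $\mcb$. So its minimum is attained at a point $z_*\in\mcs$, where $u_s=0$ and $u_n<0$.

On $\mcs$ we have $\nabla P=-an$, so \eqref{euler} becomes $qu_s=-a\sin\theta$ and $qv_s=a\cos\theta-g$. The equations $u_X+v_Y=0$ and $v_X-u_Y=\Upsilon$ give $u_n=v_s-\Upsilon\cos\theta$. Consequently
\begin{equation}\label{zstar}
a\sin\theta=0,\qquad g+\Upsilon u>a\cos\theta\qquad\text{at }z_* .
\end{equation}

{\it Case 1: $a(z_*)=0$.} Then $g+\Upsilon u>0$ at $z_*$, and hence throughout $\Ob$. At an interior minimum of $P$ we would have $|\nabla\lambda|=g$, and so $q>0$ by \eqref{euler}. Then \eqref{Xi} would give $q^2\Delta P=-2g(g+\Upsilon u)<0$, which is impossible. As $P_Y=-g$ on $\mcb$, it follows that $P>0$ in $\Om$. Near $\mcs$, where $q>0$, the same equation gives $\Delta P\le C|\nabla P|$. Hopf's lemma yields $a(z_*)>0$, a contradiction.

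{\it Case 2: $\sin\theta=0$ at $z_*$.} Then $\cos\theta=-1$ there, and \eqref{surf} and \eqref{zstar} give $q^2\theta_s>-\Upsilon u\ge0$. So $n(z_*)=(0,-1)$, and the height along $\mcs$ has a nondegenerate local maximum $Y_*$ at $z_*$. Geometrically, $z_*$ is the top of a pocket of air. Let $\mca$ be the air region, that is, the component of the complement of $\mcs$ that does not contain $\Om$. For small $\varepsilon>0$, the set $\mca\cap\{Y\ge Y_*-\varepsilon\}$ has a component $\mca_*$ that lies in $\{Y<Y_*\}$ and has $z_*$ on its boundary.

At any point of $\mcs$ with $n=(0,-1)$ we have $u=-\sqrt{2gy}$. Since $z_*$ minimizes $u$, no such point lies below the level $Y_*$. We can therefore extend $n$ to a $C^1$ field $\nu=(\nu_1,\nu_2)$ on the plane, with $|\nu|\le1$, such that $1+\nu_2\ge c>0$ for $Y\le Y_*-\varepsilon/2$. Let $\zeta(Y)\ge0$ be smooth, equal to $1$ for $Y\le Y_*-\varepsilon$ and to $0$ for $Y\ge Y_*-\varepsilon/2$. The field $\zeta(Y)(\nu_1,1+\nu_2)$ has a nonnegative component along $n$ on $\mcs$, so its forward flow maps $\mca$ into itself. This flow never decreases $Y$, and below the level $Y_*-\varepsilon$ it increases $Y$ at a rate of at least $c$.

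Since $\mca$ is connected, it contains a path from a point of $\mca_*$ with $Y>Y_*-\varepsilon/2$ to a point above all of $\mcs$. In finite time the flow carries this path to a path in $\mca\cap\{Y\ge Y_*-\varepsilon\}$ with the same endpoints. Such a path cannot leave $\mca_*$, and we again have a contradiction.
\end{proof}

\section{Bound on the slopes of the waves}

Throughout this section we consider a downstream wave that satisfies \eqref{hyp}.

\begin{theorem}\label{slope}
We have $\cos\theta\ge1/3$ in $\Ob$. If the vorticity is constant, then $\cos\theta>1/\sqrt2$ in $\Ob$.
\end{theorem}

By Theorem \ref{graph} we may take $|\theta|<\pi/2$. Since $\theta$ satisfies \eqref{div} and vanishes on $\mcb$, it suffices to prove the inequalities on $\mcs$. We introduce the flow force function
\[\F(X,Y)=\int_Y^{\eta(X)}(P+u^2)(X,Y')\,dY' .\]
It vanishes on $\mcs$. Equation \eqref{euler} gives $(P+u^2)_X+(uv)_Y=0$, and therefore, in the coordinates $(X,y)$,
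\begin{equation}\label{dF}
d\F=P\,dy+u\,d\psi,\qquad\text{that is,}\quad \F_X=uv,\quad \F_y=P+u^2 .
\end{equation}
Differentiating once more, we find
\begin{equation}\label{lapF}
\Delta\F=g+2\omega u .
\end{equation}
The ratio $\F/\psi$ tends to $u$ at the surface. A lower bound for $\F$ thus gives a lower bound for $u$ on $\mcs$, where $q=\sqrt{2gy}$ is known.

Let $D$ be a relatively open subset of $\{(y,t):y>0,\ 0<t\le M\}$. We call $G\in C(\overline D)\cap C^2(D)$ a {\it barrier} on $D$ if, with $N=2\Gamma(t)+2gy-2G_y$,
\begin{equation}\label{bar}
N>G_t^2,\qquad N\,G_{tt}+2G_tG_{yt}+G_{yy}\ge g+\omega(t)\,G_t\qquad\text{in }D.
\end{equation}

\begin{lemma}\label{comp}
Let $G$ be a barrier on $D$, and let $w=\F-G(y,\psi)$. If $w\ge0$ at all points of $\Ob$ where $(y,\psi)\in\overline D\setminus D$, then $w\ge0$ at all points where $(y,\psi)\in\overline D$.
\end{lemma}

\begin{proof}
Suppose that $w$ has a negative minimum, and let $Z$ be the closed set on which it is attained. Then $(y,\psi)\in D$ on $Z$, so $Z$ does not meet $\mcs$. By \eqref{dF} and \eqref{defP},
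\begin{equation}\label{dw}
\begin{aligned}
w_X&=v\,(u-G_t),\\
w_y&=P-G_y+u(u-G_t)=\tfrac12\big\{N-G_t^2+(u-G_t)^2-v^2\big\}.
\end{aligned}
\end{equation}
Hence $w_y>0$ wherever $v=0$. It follows that $Z$ does not meet $\mcb$, and that $v\ne0$ on $Z$.

Near a point of $Z$, \eqref{dw} now shows that $u-G_t$ and $N-q^2=2(P-G_y)$ are both $O(|\nabla w|)$. Using \eqref{lapF} and \eqref{bar}, we obtain
\begin{equation}\label{lapw}
\Delta w=g+2\omega u-\big(G_{yy}+2uG_{yt}+q^2G_{tt}+\omega G_t\big)\le C|\nabla w| .
\end{equation}
By the strong minimum principle $Z$ is open. Thus $Z=\Ob$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slope} for constant vorticity]
Let $\omega\equiv\Upsilon\ge0$. We take as barrier the flow force function of an exact flow beneath a straight free surface of slope $1$. In the sector $|X|\le y$ write $X=r\sin(\phi-\pi/4)$ and $y=r\cos(\phi-\pi/4)$, with $0\le\phi\le\pi/2$. Put
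\[\hat\psi=\frac23\,A\,r^{3/2}\sin\frac{3\phi}2+\frac\Upsilon4\,(X+y)^2,\qquad A=(\sqrt2\,g)^{1/2}.\]
Then $\Delta\hat\psi=\Upsilon$. We mark with a hat the quantities formed from $\hat\psi$ as in Section 2. On the side $X=-y$ we have $\hat\psi=0$ and $\hat u=\hat v=\sqrt{gy}$, and hence $\hat P=0$. For $r>0$ and $0\le\phi<\pi/2$,
\[\hat v=A\,r^{1/2}\cos\Big(\frac\phi2+\frac\pi4\Big)+\frac\Upsilon2\,(X+y)>0 .\]
On the side $X=y$ the function $\hat\psi$ equals
\[\Psi_1(y)=\tfrac23\sqrt{2g}\,y^{3/2}+\Upsilon y^2 .\]
So $(X,y)\mapsto(y,\hat\psi)$ maps the open sector diffeomorphically onto $\{0<t<\Psi_1(y)\}$.

The form $\hat P\,dy+\hat u\,d\hat\psi$ is closed, by \eqref{euler}, and it vanishes along $X=-y$. Write its primitive that vanishes there as $G(y,\hat\psi)$. Then $G_y=\hat P$, $G_t=\hat u$ and $N=\hat q^2$, so that $N-G_t^2=\hat v^2>0$. Identity \eqref{lapF} for $\hat\psi$ says that the second condition in \eqref{bar} holds with equality. Thus $G$ is a barrier on $D=\{0<t<\Psi_1(y),\ t\le M\}$.

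We check that $(y,\psi)\in D$ throughout $\Om\cup\mcb$. Since $P>0$, on each vertical line we have $\psi_y\le q<(2\Upsilon\psi+2gy)^{1/2}$. On the other hand,
\[\Psi_1'=\sqrt{2gy}+2\Upsilon y\ge(2\Upsilon\Psi_1+2gy)^{1/2}.\]
As $\psi<\Psi_1(y)$ at the surface, this inequality persists down to the bed.

Lemma \ref{comp} now gives $w\ge0$ in $\Ob$. By \eqref{dw} and \eqref{lapw}, the set of zeros of $w$ in $\Om$ is open and relatively closed. It is not all of $\Om$, because $w_y>0$ on $\mcb$. Hence $w>0$ in $\Om$. On $\mcs$ we have $w=0$, and therefore $0\le w_y=u(u-\sqrt{gy})$. If $u=\sqrt{gy}$ at some point of $\mcs$, then $\nabla w=0$ and $v\neq0$ there. In that case \eqref{lapw} holds near this point, and Hopf's lemma is contradicted. So $u>\sqrt{gy}=q/\sqrt2$ on $\mcs$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slope} in the general case]
No exact flow is available now, and we use two barriers in succession.

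Let $\Psi\ge0$ solve $\Psi'=(2\Gamma(\Psi)+2gy)^{1/2}$ with $\Psi(0)=0$. Such a solution exists by Peano's theorem. It is strictly increasing and reaches the value $M$, because $\Psi'\ge\sqrt{2gy}$. Let $\delta$ be its inverse function on $[0,M]$, and let $U=\Psi'\circ\delta$. For $0<t\le M$,
\begin{equation}\label{U}
U^2=2\Gamma+2g\delta,\qquad \delta'=\frac1U,\qquad UU'=\omega+\frac gU .
\end{equation}
We claim that
\begin{equation}\label{adm}
\delta(\psi)<y\quad\text{in }\Ob .
\end{equation}
This is true on $\mcs$. Suppose that $y-\delta(\psi)$ has a first zero on some descending vertical line. There $P>0$ gives $q<U(\psi)$, so the derivative $1-u/U$ of this function is positive. This is impossible at a first zero.

The first barrier is
\[G_0(t)=\int_0^tU(\tau)\,d\tau\qquad\text{on }\{\delta(t)<y\}.\]
Here $N=2\Gamma+2gy>U^2$ and $NU'\ge U^2U'=g+\omega U$, so \eqref{bar} holds. By \eqref{adm} and Lemma \ref{comp},
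\begin{equation}\label{F0}
\F\ge G_0(\psi)\quad\text{in }\Ob .
\end{equation}
Since $U(0)=0$, this does not yet bound $u$ on the surface.

The second barrier is
\[G(y,t)=\int_0^t\mu(y,\tau)\,d\tau,\quad \mu=\Big(\frac23\,U^2+\frac29\,gy\Big)^{1/2},\qquad\text{on }D=\Big\{\delta(t)<\frac{2y}3\Big\}.\]
To verify \eqref{bar}, note that
\[\frac U\mu\le\sqrt{\frac32}<\frac54,\qquad \mu\mu_y=\frac g9,\qquad \mu\mu_t=\frac23\Big(\omega+\frac gU\Big).\]
In the integrals below we substitute $\sigma=\delta(\tau)$, so that $d\tau=U\,d\sigma$ and $U^2\ge2g\sigma$. In $D$ we then have
\begin{align*}
G_y&=\frac g9\int_0^t\frac{d\tau}\mu\le\frac g9\cdot\frac54\cdot\frac{2y}3<\frac{gy}{10},\\
-G_{yy}&=\frac{g^2}{81}\int_0^t\frac{d\tau}{\mu^3}
\le\frac{g}{81}\cdot\frac54\int_0^{2y/3}\frac{d\sigma}{\frac43\sigma+\frac29y}
=\frac{5\log5}{432}\,g<\frac g{50}.
\end{align*}
The first estimate gives
\[N-\tfrac32\mu^2=2g(y-\delta)-2G_y-\tfrac13gy>\big(\tfrac23-\tfrac15-\tfrac13\big)gy>0 .\]
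In particular $N>G_t^2$. Moreover $NG_{tt}\ge\frac32\mu^2\mu_t=\mu(\omega+g/U)\ge\omega\mu+\frac45g$, and therefore
\[NG_{tt}+2G_tG_{yt}+G_{yy}\ge\omega G_t+\big(\tfrac45+\tfrac29-\tfrac1{50}\big)g>\omega G_t+g .\]
Thus $G$ is a barrier.

It remains to compare $\F$ and $G$ on $\overline D\setminus D$. Where $\psi=0$ both vanish. Where $\delta(t)=2y/3$, we use $(\mu-U)U\le\frac12(\mu^2-U^2)=\frac19gy-\frac16U^2$ to get
\[G-G_0=\int_0^{2y/3}(\mu-U)\,U\,d\sigma\le\int_0^{2y/3}\Big(\frac{gy}9-\frac{g\sigma}3\Big)d\sigma=0 .\]
So $\F\ge G$ there, by \eqref{F0}. Lemma \ref{comp} yields $\F\ge G(y,\psi)$ wherever $\delta(\psi)\le2y/3$, and in particular near $\mcs$. Dividing by $\psi$ and approaching the surface, we conclude that $u\ge\mu(y,0)=q/3$ on $\mcs$.
\end{proof}

\section{Bound on the heights of the waves}

The bound on the height comes from an inequality that involves only the profile. Its proof applies the Cauchy--Schwarz inequality on each streamline, a device familiar from rigidity theorems for flows with vorticity of one sign, such as those of \cite{GPSY}.

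\begin{theorem}\label{height}
Every downstream wave that satisfies \eqref{hyp} has
\begin{equation}\label{iso}
\Big(\int_\mcs\sqrt y\,ds\Big)^2\le L\int_\mcs y\,dX .
\end{equation}
If $y_0=\min_\mcs y$ is less than $y_1=\max_\mcs y$, then $y_0+\sqrt{y_0y_1}+y_1\le 3L/8$.
\end{theorem}

\begin{proof}
By Theorem \ref{graph}, the level sets of $\psi$ are graphs. Let $I(t)=\int_{\{\psi=t\}}q\,ds$. The divergence theorem gives $I(t)-I(0)=\iint_{\{\psi<t\}}\omega\,dX\,dY$. By the coarea formula,
\[I(t)I'(t)=\omega(t)\int_{\{\psi=t\}}q\,ds\int_{\{\psi=t\}}\frac{ds}q\ge\omega(t)L^2 .\]
Hence
\[I(0)^2+2L^2\Gamma(M)\le I(M)^2\le L\int_\mcb q^2\,dX=2L\int_\mcb\lambda\,dX+2L^2\Gamma(M).\]
By \eqref{euler} the field $(uv,v^2-\lambda)$ has zero divergence, so that $\int_\mcb\lambda\,dX=\int_\mcs\lambda\,dX$. Since $q^2=2\lambda=2gy$ on $\mcs$, we obtain \eqref{iso}.

The triangle inequality for the integral of the vector $\sqrt y\,(dX,|dy|)$, combined with \eqref{iso}, gives
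\[\Big(\int_\mcs\sqrt y\,|dy|\Big)^2\le L\int_\mcs y\,dX-\Big(\int_\mcs\sqrt y\,dX\Big)^2 .\]
The right side is $L^2$ times the variance of $\sqrt y$, so it is at most $\frac14L^2(\sqrt{y_1}-\sqrt{y_0})^2$. In one period $y$ passes from $y_0$ to $y_1$ and back, so the integral on the left is at least $\frac43(y_1^{3/2}-y_0^{3/2})$. We finish by taking square roots and dividing by $\sqrt{y_1}-\sqrt{y_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is Theorem \ref{graph}. Part (ii) follows from Theorem \ref{slope}, because the slope of a streamline is $\tan\theta$. Part (iii) states that $y_1-y_0<y_1<3L/8$, and this follows from Theorem \ref{height} since $y_0>0$. For solitary waves see the Appendix.
\end{proof}

\section{Existence of waves of extreme form}

We start from the global bifurcation theorem of Constantin and Strauss \cite{CS}. When $\omega\ge0$ it holds without restriction on $L$ and $M$; see \cite[Section 3]{SW}. For $L$, $M$ and $\omega$ as in Theorem \ref{ext}, it provides a sequence of waves $(\psi_j,\eta_j,Q_j)$, even in $X$, such that
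\[u_j>0\ \text{ in }\Ob_j,\qquad \eta_j'>0\ \text{ on }(-L/2,0),\qquad \min_{\Ob_j}u_j\to0 .\]
These waves are downstream and satisfy \eqref{hyp}.

\begin{proof}[Proof of Theorem \ref{ext}]
We omit the index $j$ where possible. The letters $c$ and $C$ denote positive constants independent of $j$. Lemma \ref{nostag} and Theorem \ref{slope} give $u\ge\frac13\sqrt{2gy_0}$ in $\Ob$. Hence $y_0\to0$, so the crests approach the stagnation level. By \eqref{U} and \eqref{adm} we have $\psi\le U(M)\delta(\psi)\le U(M)y$, and $Q/2g>\delta(M)$. Since $P\ge0$, it follows that
\begin{equation}\label{qy}
q^2\le2gy+2\Gamma(\psi)\le Cy\quad\text{in }\Ob .
\end{equation}

{\it The waves do not become flat.} By the maximum principle, $\theta>0$ in the part of $\Om\cup\mcs$ where $-L/2<X<0$. Let $\varphi$ be a Lipschitz function with compact support in that part. We multiply the first equation in \eqref{div} by $\varphi^2/\theta$ and integrate by parts. Using \eqref{surf} and the inequality $\nabla\theta\cdot\nabla(\varphi^2/\theta)\le|\nabla\varphi|^2$, we get
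\begin{equation}\label{test}
g\int_\mcs\frac{\sin\theta}\theta\,\varphi^2\,ds\le\iint_\Om q^2|\nabla\varphi|^2\,dX\,dY .
\end{equation}
Suppose that $y_1\to0$ along a subsequence, and put $R=(y_1\delta(M))^{1/2}$. Take $\varphi=\zeta(X)\chi(y)$, where $\zeta\not\equiv0$ is a fixed smooth function with compact support in $(-L/2,0)$. Let $\chi$ equal $1$ for $y\le y_1$, equal $\log(R/y)/\log(R/y_1)$ for $y_1\le y\le R$, and vanish for $y\ge R$. The left side of \eqref{test} is at least $c$. By \eqref{qy}, the right side is at most $C\{R^2+1/\log(R/y_1)\}$, which tends to zero. This contradiction shows that $y_1\ge c$.

{\it The depth stays bounded and positive.} Let $d=\min\eta$. The bound $y_1\ge c$ and the bound on the slope imply $I(0)\ge c$. For $0<Y<d$, the divergence theorem and $\omega\ge0$ give $\int_0^Lu\,dX\ge I(0)$. Integrating in $Y$, we find $ML\ge d\,I(0)$, so $d\le C$. Then $Q/2g<d+3L/8\le C$. By \eqref{qy} the speed $q$ is uniformly bounded, and hence $d\ge M/\max q\ge c$.

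{\it Passage to the limit.} Extend each $\psi_j$ by zero above $\mcs_j$. Along a subsequence, $Q_j\to Q$, and $\eta_j$ and $\psi_j$ converge uniformly to Lipschitz functions $\eta$ and $\psi$. The profile $\eta$ is even, positive and nondecreasing on $[-L/2,0]$. It satisfies $|\eta'|\le2\sqrt2$ and $\eta(-L/2)<\eta(0)=Q/2g$. Elliptic estimates give local $C^2$ convergence in $\Om\cup\mcb$. So the first three equations in \eqref{g} hold in the limit, as does \eqref{qy}. In particular, $\nabla\psi$ tends to zero at the surface points with $y=0$, and \eqref{g4} holds there.

Now fix a surface point with $y>0$. Near it $u_j\ge c$ on $\mcs_j$, by Theorem \ref{slope}. The positive functions $u_j$ solve $\Delta u_j=\omega'(\psi_j)u_j$ in uniformly Lipschitz domains. The weak Harnack inequality at the boundary \cite[Theorem 8.26]{GT} therefore gives $u_j\ge c$ in a fixed neighborhood of the point. In this neighborhood both equations \eqref{div} are uniformly elliptic.

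The functions $\lambda_j$ have uniformly Lipschitz boundary values, so they are uniformly H\"older continuous there \cite[Theorem 8.29]{GT}. By \eqref{div} and \eqref{surf}, the field $q_j^2\nabla\theta_j+(g,0)$ has zero divergence and is tangent to $\mcs_j$. After flattening $\mcs_j$ and reflecting evenly, \cite[Theorem 8.24]{GT} shows that the $\theta_j$ are uniformly H\"older continuous as well. The same is then true of $\nabla\psi_j$. Thus $\psi\in C^1(\Ob)$, and \eqref{g4} holds on all of $\mcs$.

{\it Only the crests reach the stagnation level.} Otherwise $\eta=Q/2g$ on an interval $(-X_0,0)$. The function $\psi$ is of class $C^2$ up to this flat piece of the surface. Since $\nabla\psi=0$ on it, we have $\psi_X=\psi_{XY}=0$ there. In the half-period $-L/2<X<0$ the function $\psi_X$ is nonnegative and solves $\Delta\psi_X=\omega'(\psi)\psi_X$. Hopf's lemma and the strong maximum principle force $\psi_X\equiv0$. Then $\psi$ depends only on $Y$ and vanishes on the range of $\eta$, which is an interval of positive length. So $\nabla\psi=0$ at the trough, contrary to \eqref{g4}.
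\end{proof}

\section{Physical interpretation}

Let a wave travel in the positive $X$-direction, faster than the water at its surface. In a parallel flow $\omega$ is the rate at which the horizontal velocity increases with height. Condition \eqref{down} therefore describes the current set up by a following wind. Such a current need not have a linear profile, and in deep water its shear is concentrated near the surface. The bounds of Theorem \ref{main} remain the same however thin and intense the sheared layer is.

By part (i), a steady wave of constant vorticity can overhang, or contain a critical layer, only if it travels upstream. The constructions in \cite{CH,DDMW,Go} show that overhanging does occur in that case. The inequality $a>0$ in Theorem \ref{graph} is the Rayleigh--Taylor sign condition. It thus holds for every downstream wave covered by \eqref{hyp}, whereas every overhanging wave has a pressure sink \cite{SW}.

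Part (iii) limits speeds as well as heights. Relative to a nontrivial downstream wave, the surface water moves more slowly than $\sqrt{3gL/4}$. The total head exceeds the depth at the trough by less than $3L/8$. For constant vorticity $\Upsilon$, the proof of Theorem \ref{slope} also bounds the flux by $M<\Psi_1(Q/2g)$. Finally, part (i) supplies the hypotheses of \cite{LWW}, where it is proved that a unidirectional flow of constant favorable vorticity $\Upsilon>0$ beneath a graph has wave height less than $2g/\Upsilon^2$. Hence every periodic downstream wave of constant vorticity $\Upsilon>0$ is inclined at less than $45^\circ$ and has height less than
\[\min\Big\{\frac{3L}8,\ \frac{2g}{\Upsilon^2}\Big\}.\]

\section{Appendix}

We describe the changes needed for solitary waves. By a solitary wave we mean a solution of \eqref{g} in which periodicity is replaced by the following conditions. Outside a compact set, $\mcs$ is the graph of a function that tends to some $h\in(0,Q/2g)$ and whose derivative tends to zero. As $|X|\to\infty$, the stream function converges uniformly, together with its derivatives of order at most two, to that of a parallel flow of depth $h$.

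Under \eqref{down} this parallel flow is itself a flat periodic downstream wave. It has $u>0$, $\theta=0$, $\nabla\lambda=0$ and $P=g(h-Y)$, and the inequalities of Section 4 hold for it.

In Lemma \ref{nostag} we integrate over $\Om\cap\{|X|<R\}$ and let $R\to\infty$. The lateral boundary terms tend to zero because $\nabla\lambda\to0$. The integral of $\theta_s$ tends to zero by the theorem of turning tangents.

Elsewhere in Sections 3 and 4, periodicity served only to ensure that certain extrema are attained. At infinity, $u$ is bounded below by a positive constant, $H$ is bounded above by a negative constant, and $\theta$ tends to zero. The lower limits at infinity of $P$, of $\Xi$ for $K\ge0$, and of each function $w$ used in Section 4 are nonnegative. Hence each extremum that was shown to be impossible would again be attained at a finite point, and the proofs apply unchanged.

\end{document}
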